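\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\absconv}{absconv}
\DeclareMathOperator{\polylog}{polylog}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\X}{\mathbf{X}}
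\newcommand{\Y}{\mathbf{Y}}
\newcommand{\bD}{\boldsymbol{\Delta}}
\newcommand{\bG}{\boldsymbol{\Gamma}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bphi}{\boldsymbol{\phi}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\one}{\mathbf{1}}

\title{Reweighting Down to the Inversion Bias for\\ Optimal Resistance Sparsifiers and $\ell_1$ Dimension Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Graph algorithms and metric embeddings often replace a long sum of positive semidefinite matrices by a short reweighted subsum.
The standard guarantee is spectral and costs $\Theta(n/\epsilon^2)$ terms, which is wasteful when only the distances between $n$ points matter.
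For the effective resistances of an $n$-vertex graph, the best known sparsifiers have $\min\{O(n/\epsilon^2),\,n\polylog(n)/\epsilon\}$ edges, and the optimal size has remained open.

We show that the optimal error is of the order of the \emph{inversion bias}, the second-order term in the expansion of the reweighted inverse.
For any $n$ points, a deterministic polynomial-time algorithm keeps $O(n/\epsilon)$ terms and preserves all pairwise distances within $1\pm\epsilon$, in the norm of the matrix and in that of its inverse.
Hence every weighted graph has a resistance sparsifier with $O(n/\epsilon)$ edges.
No choice of weights does better: every simple $D$-regular graph needs $\Omega(n\min\{D,1/\epsilon\})$ edges, and the complete graph needs asymptotically exactly $n/(4\epsilon)$.
The same algorithm embeds any $n$ points of $\ell_1$ into $O(n/\epsilon)$ dimensions with distortion $1+\epsilon$, improving the bound $O(n/\epsilon^2)$ of Newman and Rabinovich.
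\end{abstract}

\section{Introduction}

A graph Laplacian, a Gram matrix and a finite $\ell_1$ metric can each be written as a sum $\A=\sum_i\A_i$ of many simple positive semidefinite matrices.
Sparsification looks for weights $s_i\ge0$, most of them zero, such that $\tilde\A=\sum_is_i\A_i$ can stand in for $\A$.
In dimension $n$, keeping $m$ terms suffices to preserve every quadratic form with relative error $O(\sqrt{n/m})$, and this rate is optimal~\cite{BSS,SS}.

Our main example is the \emph{effective resistance} $R_{uv}=(\ee_u-\ee_v)^\top\LL^\dagger(\ee_u-\ee_v)$ in a graph with Laplacian $\LL$.
Resistances determine commute times and the edge marginals of random spanning trees.
Dinitz, Krauthgamer and Wagner~\cite{DKW} asked how many reweighted edges are needed to preserve all of them within a factor $1\pm\epsilon$.
The known constructions that beat the spectral rate use cycle or cluster decompositions of the graph, and all of them lose logarithmic factors in $n$.
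For fixed $\epsilon$ and large $n$, none improves on $O(n/\epsilon^2)$.

Work on random sampling exhibits a scale finer than the spectral one.
Niu, Garg, Derezi\'nski and Liao~\cite{NGDL} show that the spectral distortion is the wrong scale at which to study a sampled inverse or projection.
Expanding the inverse exposes bias and variance terms that are sums weighted by leverage scores.
These have order $n/m$, the square of the distortion, and the sampling weights can be tuned to act at this finer scale.
Their guarantees are averages over the sample.
A sparsifier must be accurate on all $\binom n2$ pairs at once, and independent sampling then still has fluctuations of order $\sqrt{n/m}$.

We reach this second-order scale with a single, deterministically chosen set of weights.
A leverage-type second-moment bound shows that the fluctuations exceed $n/m$ in so few places that the weights can suppress all of them.
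What remains is the inversion bias, and we prove that no weights can remove it from all pairs.
The optimal error is therefore $\Theta(n/m)$.

\subsection{Our contributions}

We prove one general theorem and draw two sets of consequences.
\begin{enumerate}
\item Theorem~\ref{thm:main} reweights any sum of positive semidefinite matrices so that $O(n/\epsilon)$ terms preserve all pairwise distances among $n$ points, for both $\A$ and $\A^{-1}$. It uses no graph structure.
\item Section~\ref{sec:apps} determines the size of resistance sparsifiers. The upper bound is $O(n/\epsilon)$ for all weighted graphs (Theorem~\ref{thm:upper}), and a matching lower bound holds for \emph{every} regular graph of large enough degree (Theorem~\ref{thm:lower}). For the complete graph we find the leading constant (Theorem~\ref{thm:complete}).
\item Theorem~\ref{thm:lp} reduces $n$ points of $\ell_1$ to dimension $O(n/\epsilon)$, which is optimal among methods that select and rescale coordinates.
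\end{enumerate}

\subsection{Related work}

Four lines of research bear on our results. The bounds quoted as the best are the best known to us.

\paragraph{Resistance sparsifiers.}
Dinitz et al.~\cite{DKW} obtained $\tilde O(n/\epsilon)$ edges for dense regular expanders and conjectured the same for all graphs.
For the complete graph they proved the lower bound $\Omega(n/\sqrt\epsilon)$, with a stronger bound for regular sparsifiers.
Data structures of size $\tilde O(n/\epsilon)$ that are not graphs appear in~\cite{JS}, building on~\cite{ACKQWZ}.
Chu et al.~\cite{CGPSSW} proved the conjecture by short cycle decompositions, and later work~\cite{LWZ,JSSTZ} gave other constructions with $n\polylog(n)/\epsilon$ edges.
We use an observation from~\cite{CGPSSW}: a $\sqrt\epsilon$ spectral approximation lets one pass from a quadratic form of the matrix to the corresponding form of its inverse.
Recent results on deterministic spectral sparsifiers~\cite{LV} and determinant sparsifiers~\cite{LY} concern different guarantees.

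\paragraph{Dimension reduction in $\ell_1$.}
Every $n$-point subset of $\ell_1$ embeds isometrically in dimension $\binom n2$, and order $n^2$ can be necessary~\cite{Ball}.
For distortion $1+\epsilon$, Schechtman~\cite{Sch} obtained $O(n\log n/\epsilon^2)$.
Newman and Rabinovich~\cite{NR} removed the logarithm using spectral sparsification.
The lower bound is $n^{1-O(1/\log(1/\epsilon))}$~\cite{ACNN}, following~\cite{BC}.
Our bound $O(n/\epsilon)$ meets the isometric bound at $\epsilon\approx1/n$.

\paragraph{Inversion bias.}
The inverse of an unbiased sketch is biased.
This effect was quantified for sparse sketches in~\cite{DLDM}, for row sampling in~\cite{NLLM}, and for the induced oblique projections in~\cite{NGDL}.
Our analysis resembles~\cite{NGDL} in the separation of the error into a linear fluctuation and a bias, and in bounding both through leverage scores.
We do not use its theorems as black boxes, and our weights come from a walk instead of a closed formula.

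\paragraph{Discrepancy walks and nets.}
Freezing linear constraints as they become tight is the method of Lovett and Meka~\cite{LM}.
Sparsification by repeated partial coloring is due to Reis and Rothvoss~\cite{RR}.
Our spectral potential and its analysis come from~\cite{BSS,ALO,PV,LWZ}; sums of matrices of higher rank were treated in~\cite{SHS}.
The recursion in Lemma~\ref{lem:gen} is modeled on the distance oracles of Thorup and Zwick~\cite{TZ} and on density nets~\cite{CDG}.
The new steps are to turn this recursion into generators of linear total squared length, and to control all inner products of these generators at scale $n/m$.

\paragraph{Notation.}
Vectors and matrices are set in bold.
We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_F$ for the Frobenius norm, $\dagger$ for the pseudoinverse, and $\preceq$ for the positive semidefinite (p.s.d.) order.
The statement $a=(1\pm\epsilon)b$ means $|a-b|\le\epsilon b$.
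For a finite list $\mathcal H$ of vectors, $\absconv(\mathcal H)$ consists of the combinations $\sum_a c_a\h_a$ with $\sum_a|c_a|\le1$.
Running times count operations on real numbers, with roots of univariate polynomials, and hence eigendecompositions, available exactly.

\section{Preliminaries}\label{sec:pre}

We fix the terms used in the statements.

\begin{definition}[\textbf{Reweighting and leverage scores}]
Let $\A_1,\dots,\A_m\in\RR^{d\times d}$ be p.s.d.\ with $\A=\sum_i\A_i$ invertible.
A \emph{reweighting} is a matrix $\A_\s=\sum_is_i\A_i$ with $\s\in\RR^m_{\ge0}$, and its \emph{size} is the number of nonzero $s_i$.
The whitened terms $\B_i=\A^{-1/2}\A_i\A^{-1/2}$ sum to $\I_d$, and $\ell_i=\tr\B_i$ is the \emph{leverage score} of term $i$.
For $\x\in\RR^m$ we put $\bD(\x)=\sum_ix_i\B_i$.
\end{definition}

\begin{definition}[\textbf{Resistance sparsifier},~\cite{DKW}]
Let $G$ be a connected graph on $n\ge2$ vertices with positive edge weights and resistances $R^G_{uv}$.
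A connected weighted graph $H$ on the same vertices is an \emph{$\epsilon$-resistance sparsifier} of $G$ if $R^H_{uv}=(1\pm\epsilon)R^G_{uv}$ for all $u,v$.
\end{definition}

Our upper bounds produce reweighted subgraphs of $G$. Our lower bounds hold for arbitrary $H$.

The weights $\s=\one+\x$ give $\A_\s=\A^{1/2}(\I+\bD)\A^{1/2}$ with $\bD=\bD(\x)$. When $\I+\bD$ is invertible,
\begin{equation}\label{eq:split}
(\I+\bD)^{-1}-\I=\underbrace{-\bD}_{\text{fluctuation}}+\underbrace{\bD(\I+\bD)^{-1}\bD}_{\text{inversion bias}} .
\end{equation}

\begin{remark}[\textbf{The two scales}]\label{rem:scales}
For independent random signs $x_i$ and terms of rank one, $\EE[\bD]=0$ and $\EE[\bD^2]=\sum_i\ell_i\B_i$.
The analogue of this leverage-weighted sum is what the debiasing weights of~\cite{NLLM,NGDL} cancel in expectation.
With equal leverage scores it equals $(d/m)\I$.
The fluctuation is larger: in the direction of the range of $\B_i$, its standard deviation can be of order $\sqrt{d/m}$.
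\end{remark}

The next section brings the first term of \eqref{eq:split} down to the size of the second, on all differences of $n$ given points.

\section{Sparse reweighting at the scale of the inversion bias}\label{sec:main}

Our general result is the following.

\begin{theorem}[\textbf{Pairwise distances for a matrix and its inverse}]\label{thm:main}
There is an absolute constant $C_0$ with the following property.
Let $\A_1,\dots,\A_m\in\RR^{d\times d}$ be p.s.d.\ with $\A=\sum_i\A_i$ invertible.
Let $\z_1,\dots,\z_n\in\RR^d$ with $n\ge d$, let $\C\in\RR^{n\times m}$, and let $\epsilon\in(0,1)$.
A deterministic polynomial-time algorithm finds a reweighting $\A_\s$ of size at most $C_0n/\epsilon$ such that $\C\s=\C\one$,
\begin{equation}\label{eq:spec}
(1-\sqrt\epsilon)\A\preceq\A_\s\preceq(1+\sqrt\epsilon)\A,
\end{equation}
and, for every difference $\z=\z_u-\z_v$,
\begin{align}
\z^\top\A_\s\z&=(1\pm\epsilon)\,\z^\top\A\z,\label{eq:fwd}\\
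\z^\top\A_\s^{-1}\z&=(1\pm\epsilon)\,\z^\top\A^{-1}\z.\label{eq:inv}
\end{align}
\end{theorem}

The size is within a constant factor of what \eqref{eq:spec} alone requires when $d$ is of order $n$.
The proof, in Appendix~\ref{app:main}, rests on two lemmas.
The first replaces the $\binom n2$ differences by a list of linear total squared length.

\begin{lemma}[\textbf{Generators for all differences}]\label{lem:gen}
For any points $\y_1,\dots,\y_n\in\RR^d$, one can compute in polynomial time a list $\mathcal H$ of vectors, each of norm at least one, such that
\[
\sum_{\h\in\mathcal H}\|\h\|^2\le600n
\qquad\text{and}\qquad
\y_u-\y_v\in\|\y_u-\y_v\|\cdot\absconv(\mathcal H)\quad\text{for all }u,v.
\]
\end{lemma}

A list of $O(n)$ normalized differences with this property, up to a constant, would be a spanner of linear size and constant stretch.
Such spanners need not exist.
The lemma avoids this obstacle by letting a few generators be long.
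The second lemma deletes a quarter of the terms while controlling every inner product of generators.

\begin{lemma}[\textbf{Partial coloring with entrywise control}]\label{lem:walk}
Let $m\ge20$, and let $\B_1,\dots,\B_m$ be p.s.d.\ with sum $\I_d$.
Let $\h_1,\dots,\h_N\in\RR^d$ and $\tau>0$ satisfy $\sum_a\|\h_a\|^2\le\tau$.
Let $\mathcal L\subseteq\RR^m$ be a subspace of codimension at most $m/10$.
A deterministic polynomial-time algorithm finds $\x\in[-1,1]^m\cap\mathcal L$, with at least $m/4$ coordinates equal to $-1$, such that
\[
\|\bD(\x)\|\le1200\sqrt{d/m}
\qquad\text{and}\qquad
\max_{a,b}|\h_a^\top\bD(\x)\h_b|\le64\,\tau/m .
\]
\end{lemma}

With $\tau=O(n)$, the second bound makes the fluctuation in \eqref{eq:split} of order $n/m$ on every difference.
The first bound makes the bias of order $n/m$ in every direction.

\begin{remark}[\textbf{Constants}]
The proof gives $C_0=5\cdot10^8$. We have not optimized this constant or the running time.
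\end{remark}

\section{Application to resistance sparsifiers and $\ell_1$ dimension reduction}\label{sec:apps}

We first treat graphs, where the inverse is the object of interest, and then finite subsets of $\ell_p$.

\subsection{Lower and upper bounds for resistance sparsifiers}

One might hope that debiased weights push the error below $n/m$.
They cannot do so on all pairs, for any regular graph.

\begin{theorem}[\textbf{Lower bound for every regular graph}]\label{thm:lower}
Let $G$ be a connected, simple, unweighted $D$-regular graph on $n\ge 2$ vertices, and let $\epsilon\in(0,1/2]$.
Every $\epsilon$-resistance sparsifier of $G$ has at least $\min\{nD/4,\ n/(192\epsilon)\}$ edges.
\end{theorem}

The proof, in Appendix~\ref{app:lower}, estimates the trace of the bias term in \eqref{eq:split} in two ways.
Accuracy on the edges of $G$ and of $H$ makes this trace $O(\epsilon n)$, while sparsity makes it $\Omega(n^2/m)$.
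Theorem~\ref{thm:main} supplies the matching construction (Appendix~\ref{app:upper}).

\begin{theorem}[\textbf{Resistance sparsifiers with $O(n/\epsilon)$ edges}]\label{thm:upper}
For every connected weighted graph $G$ on $n$ vertices and every $\epsilon\in(0,1)$, a deterministic polynomial-time algorithm finds a reweighted subgraph $H$ with at most $C_0n/\epsilon$ edges that is an $\epsilon$-resistance sparsifier of $G$.
Moreover, $H$ has the same weighted degrees as $G$, and $(1-\sqrt\epsilon)\LL_G\preceq\LL_H\preceq(1+\sqrt\epsilon)\LL_G$.
\end{theorem}

Since the degrees are unchanged, all commute times are also preserved within $1\pm\epsilon$.
Together with the choice $H=G$, the two theorems give the following. Table~\ref{tab:compare} lists the earlier bounds.

\begin{corollary}[\textbf{Optimal size}]
For $\epsilon\in(0,1/2]$, the smallest $\epsilon$-resistance sparsifier of any connected simple $D$-regular graph has $\Theta(n\min\{D,1/\epsilon\})$ edges.
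The worst case over all weighted $n$-vertex graphs is $\Theta(\min\{n^2,n/\epsilon\})$.
\end{corollary}

\begin{table}[t]
\centering
\caption{Number of edges in an $\epsilon$-resistance sparsifier, for $\epsilon\ge1/n$.}\label{tab:compare}
\begin{tabular}{lll}
\toprule
Reference & Upper bound & Lower bound\\
\midrule
\cite{BSS} & $O(n/\epsilon^2)$ & ---\\
\cite{DKW} & $\tilde O(n/\epsilon)$, dense regular expanders & $\Omega(n/\sqrt\epsilon)$, complete graph\\
\cite{CGPSSW,LWZ,JSSTZ} & $n\polylog(n)/\epsilon$ & ---\\
\textbf{This paper} & $O(n/\epsilon)$ & $\Omega(n/\epsilon)$, all regular graphs with $D\ge1/\epsilon$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Precise characterization for the complete graph}

For $K_n$ the inversion bias determines the leading constant as well. The proof is in Appendix~\ref{app:complete}.

\begin{theorem}[\textbf{Leading constant for $K_n$}]\label{thm:complete}
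Let $m^*(n,\epsilon)$ be the least number of edges in an $\epsilon$-resistance sparsifier of $K_n$. As $\epsilon\to0$,
\[
\frac{1-O(\epsilon)}{4\epsilon}\le\liminf_{n\to\infty}\frac{m^*(n,\epsilon)}n\le\limsup_{n\to\infty}\frac{m^*(n,\epsilon)}n\le\frac{1+O(\sqrt\epsilon)}{4\epsilon}.
\]
\end{theorem}

\begin{remark}[\textbf{Half of the scalar debiasing is optimal}]
The construction is a $k$-regular expander with equal weights.
With unbiased weights, the resistance of a non-adjacent pair is too large by a factor of about $1+1/k$, while that of an adjacent pair is correct to this order.
Full debiasing would move the whole error onto the adjacent pairs.
Inflating the weights by $1+1/(2k)$ splits it evenly, and the lower bound shows that no graph does better to leading order.
\end{remark}

\subsection{Extension to dimension reduction in $\ell_p$}

Here only the forward guarantee \eqref{eq:fwd} is needed. The proof is in Appendix~\ref{app:lp}.

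\begin{theorem}[\textbf{Dimension $O(n/\epsilon)$}]\label{thm:lp}
Let $1\le p\le2$, $\epsilon\in(0,1)$ and $\y_1,\dots,\y_n\in\RR^m$.
There is $\s\in\RR^m_{\ge0}$ with at most $C_0n/\epsilon$ nonzero entries such that
\begin{equation}\label{eq:lp}
\sum_is_i|y_u(i)-y_v(i)|^p=(1\pm\epsilon)\|\y_u-\y_v\|_p^p\qquad\text{for all }u,v.
\end{equation}
In particular, every $n$-point subset of $L_1$ embeds into $\ell_1^{O(n/\epsilon)}$ with distortion $1+\epsilon$.
For $\epsilon\le1/2$ and $n\ge4$, some point sets require $\Omega(\min\{n^2,n/\epsilon\})$ nonzero entries in \eqref{eq:lp}.
\end{theorem}

The lower bound concerns coordinate reweighting only. We do not claim that $n/\epsilon$ is optimal among all embeddings.

\section{Conclusion and perspectives}

The best error achievable by a resistance sparsifier with $m$ edges is the inversion bias, $\Theta(n/m)$.
Weights can suppress the larger first-order fluctuation on all pairs at once, and they cannot remove the bias.
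Because the upper bound ignores graph structure, it also improves dimension reduction in $\ell_1$.

We leave three questions open.
Can sparsifiers of this size be found in nearly linear time?
Do graphical spectral sketches, which must handle one arbitrary vector unknown in advance, exist with $O(n/\epsilon)$ edges?
Can general embeddings into $\ell_1$ beat dimension $n/\epsilon$?

\newpage
\appendix
\begin{center}\textbf{\Large Supplementary Material}\end{center}

The proofs appear in this order.
\begin{itemize}
\item Appendix~\ref{app:lemmas} proves four auxiliary lemmas.
\item Appendix~\ref{app:main} proves Lemmas~\ref{lem:gen} and~\ref{lem:walk}, and then Theorem~\ref{thm:main}.
\item Appendices~\ref{app:lower}--\ref{app:complete} prove the results on resistances.
\item Appendix~\ref{app:lp} proves the result on $\ell_p$.
\end{itemize}

\section{Useful lemmas}\label{app:lemmas}

The first lemma turns a bound on diagonal entries into a bound on a large subspace.

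\begin{lemma}[Small diagonal]\label{lem:diag}
Let $\bG\in\RR^{m\times m}$ be p.s.d.\ with $\sum_i\sqrt{\Gamma_{ii}}\le\sigma$, where $\sigma>0$.
There is a subspace of codimension at most $m/10$ on which $\y^\top\bG\y\le400(\sigma/m)^2\|\y\|^2$.
\end{lemma}

\begin{proof}
At most $m/20$ indices have $\sqrt{\Gamma_{ii}}>20\sigma/m$. Require $y_i=0$ for these.
The principal submatrix on the other indices has trace at most $20\sigma^2/m$.
It therefore has at most $m/20$ eigenvalues above $400\sigma^2/m^2$.
Require $\y$ to be orthogonal to the corresponding eigenvectors.
\end{proof}

The second lemma is the barrier estimate of~\cite{LWZ,PV} in the form we need.
It applies \eqref{eq:split} to a resolvent and bounds the bias term by the leverage scores in that resolvent.

\begin{lemma}[Inversion bias of the barrier]\label{lem:barrier}
Let $\B_1,\dots,\B_m$ be p.s.d.\ with sum $\I_d$. Put $\X(\x)=\diag(\bD(\x),-\bD(\x))$ and
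\[
\Phi(\x)=\min_{\mu>\|\bD(\x)\|}\Big\{\mu+\frac1m\tr\big(\mu\I_{2d}-\X(\x)\big)^{-1}\Big\}.
\]
Then $\Phi(\x)\ge\|\bD(\x)\|$ and $\Phi(0)=2\sqrt{2d/m}$.
For each $\x$ there is a subspace $\mathcal V(\x)$ of codimension at most $m/10+1$ such that, for all unit vectors $\y\in\mathcal V(\x)$ and all $0\le t\le1/(2\sqrt m)$,
\[
\Phi(\x+t\y)\le\Phi(\x)+\frac{800}m\sqrt{2d/m}\;t^2 .
\]
\end{lemma}

\begin{proof}
The largest eigenvalue of $\X(\x)$ is $\|\bD(\x)\|$, so the objective blows up at both ends of its range and the minimum is attained.
The first two claims are immediate.

Let $\mu$ be the minimizer and $\M=(\mu\I-\X(\x))^{-1}=\diag(\M_+,\M_-)$.
Stationarity gives $\tr\M^2=m$. Hence $\|\M\|\le\sqrt m$ and $\tr\M\le\sqrt{2dm}$.
For a unit vector $\y$ we have $\|\X(\y)\|\le\|\y\|_\infty\le1$, so $\Y=t\M^{1/2}\X(\y)\M^{1/2}$ has norm at most $1/2$.
Thus $\mu\I-\X(\x+t\y)=\M^{-1/2}(\I-\Y)\M^{-1/2}$ is positive definite, and $(\I-\Y)^{-1}\preceq\I+\Y+2\Y^2$.
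Using the same $\mu$ at $\x+t\y$ gives
\begin{equation}\label{eq:barrier}
\Phi(\x+t\y)\le\Phi(\x)+\frac tm\tr\big(\M^2\X(\y)\big)+\frac{2t^2}m\,q(\y),
\qquad q(\y)=\|\M\X(\y)\M^{1/2}\|_F^2 .
\end{equation}

Put $\alpha_i=\sum_\pm\tr(\M_\pm^2\B_i)$ and $\lambda_i=\sum_\pm\tr(\M_\pm\B_i)$.
The trace of a product of two p.s.d.\ matrices is at most the product of their traces. Therefore
\[
q(\ee_i)=\sum_\pm\tr\big(\B_i^{1/2}\M_\pm^2\B_i^{1/2}\cdot\B_i^{1/2}\M_\pm\B_i^{1/2}\big)\le\alpha_i\lambda_i .
\]
Since $\sum_i\alpha_i=m$ and $\sum_i\lambda_i\le\sqrt{2dm}$, Cauchy--Schwarz gives $\big(\sum_i\sqrt{q(\ee_i)}\big)^2\le m\sqrt{2dm}$.
By Lemma~\ref{lem:diag}, $q(\y)\le400\sqrt{2d/m}\,\|\y\|^2$ on a subspace of codimension at most $m/10$.
One more linear constraint removes the middle term of \eqref{eq:barrier}.
\end{proof}

The last two lemmas serve the lower bounds.

\begin{lemma}[Test vectors]\label{lem:test}
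Let $\LL$ be the Laplacian of a connected graph with weighted degrees $a_u$, and let $\bxi\perp\one$.
Then $\bxi^\top\LL^\dagger\bxi\ge2\bxi^\top\y-\y^\top\LL\y$ for every $\y$.
In particular, $\bxi^\top\LL^\dagger\bxi\ge\frac12\sum_u\xi_u^2/a_u$.
\end{lemma}

\begin{proof}
Expand $(\y-\LL^\dagger\bxi)^\top\LL(\y-\LL^\dagger\bxi)\ge0$.
Then use $\LL\preceq2\diag(a_u)$ and take $y_u=\xi_u/(2a_u)$.
\end{proof}

\begin{lemma}[Trace of the inversion bias]\label{lem:J}
Let $H$ be an $\epsilon$-resistance sparsifier of $G$ with $\epsilon<1$, and put $\E=\LL_H-\LL_G$. Then
\[
J:=\tr\big(\LL_H^\dagger\E\LL_G^\dagger\E\big)\le\Big(\epsilon+\frac\epsilon{1-\epsilon}\Big)(n-1).
\]
\end{lemma}

With $\bD=\LL_G^{-1/2}\E\LL_G^{-1/2}$ on $\one^\perp$, the number $J$ is the trace of the bias term in \eqref{eq:split}.

\begin{proof}
On $\one^\perp$ we have $\LL_H^{-1}\E\LL_G^{-1}=\LL_G^{-1}-\LL_H^{-1}$. Hence
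\[
J=\tr(\LL_G^\dagger\LL_H)+\tr(\LL_H^\dagger\LL_G)-2(n-1)
=\sum_{e\in H}w^H_eR^G_e+\sum_{e\in G}w^G_eR^H_e-2(n-1).
\]
Foster's identity $\sum_ew_eR_e=\tr(\LL^\dagger\LL)=n-1$ holds in both graphs.
So the first sum is at most $(n-1)/(1-\epsilon)$ and the second is at most $(1+\epsilon)(n-1)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}

\subsection{Intuition for Theorem~\ref{thm:main}}

This subsection is motivation only.
Take $n$ unit vectors $\h_a$ and consider the array $(\h_a^\top\bD\h_b)_{a,b}$.
The numbers $\sum_a\h_a^\top\B_i\h_a$ play the role of leverage scores: they sum to $n$, so most are $O(n/m)$.
Random signs on these terms give the array a squared Frobenius norm of order $m(n/m)^2$.
Thus only a small multiple of $m$ entries can exceed a large multiple of $n/m$.
We have $m$ weights to choose, which is enough to hold all of these entries at the threshold.
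The count would fail for $\binom n2$ vectors, which is why we first pass to generators.

\subsection{Proof of Lemma~\ref{lem:gen}}

Discard repeated points and use induction on $n$.
For $u\ne v$, write $\hat\y_{uv}=(\y_u-\y_v)/\|\y_u-\y_v\|$.
If $n\le200$, take all $\hat\y_{uv}$ with $u<v$; there are at most $100n$ of them.

Suppose $n>200$.
Let $N(u)$ index the $200$ points nearest to $\y_u$, including $u$, with ties broken arbitrarily.
Let $r_u$ be the largest distance from $\y_u$ to one of these points.
Scan the indices in nondecreasing order of $r_u$.
Add $u$ to a set $Z$ if $N(u)$ is disjoint from $N(v)$ for every $v$ already in $Z$.
Then $1\le|Z|\le n/200$.

For $u\in Z$, put $\pi(u)=u$.
For $u\notin Z$, let $\pi(u)\in Z$ be an earlier index whose neighborhood meets $N(u)$.
In both cases
\[
\|\y_u-\y_{\pi(u)}\|\le r_u+r_{\pi(u)}\le2r_u .
\]
Let $\mathcal H'$ be the list given by induction for the points indexed by $Z$. Define $\mathcal H$ to consist of
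\[
\hat\y_{uv}\ \ (v\in N(u),\ v\ne u),\qquad
8\,\hat\y_{u\pi(u)}\ \ (u\notin Z),\qquad
10\,\h\ \ (\h\in\mathcal H').
\]
Its total squared length is at most $199n+64n+100\cdot600\cdot n/200=563n$.

Fix $u\ne v$ and put $\delta=\|\y_u-\y_v\|$.
If $v\in N(u)$ or $u\in N(v)$, then one of $\pm\hat\y_{uv}$ is in the list.
Otherwise $r_u,r_v\le\delta$, and we write
\[
\y_u-\y_v=(\y_u-\y_{\pi(u)})-(\y_v-\y_{\pi(v)})+(\y_{\pi(u)}-\y_{\pi(v)}).
\]
The three terms have norms at most $2\delta$, $2\delta$ and $5\delta$.
They are combinations of elements of $\mathcal H$ whose absolute coefficients sum to at most $2\delta/8$, $2\delta/8$ and $5\delta/10$.
These add up to $\delta$. \qed

\subsection{Proof of Lemma~\ref{lem:walk}}

Put $\theta=64\tau/m$.

\paragraph{Step 1: few entries can reach the threshold.}
Define the p.s.d.\ matrix $\bG$ by $\x^\top\bG\x=\sum_{a,b}(\h_a^\top\bD(\x)\h_b)^2$.
Cauchy--Schwarz for the p.s.d.\ form $\B_i$ gives
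\[
\Gamma_{ii}=\sum_{a,b}(\h_a^\top\B_i\h_b)^2\le\Big(\sum_a\h_a^\top\B_i\h_a\Big)^2,
\qquad\text{so}\qquad
\sum_i\sqrt{\Gamma_{ii}}\le\sum_a\|\h_a\|^2\le\tau .
\]
Let $\mathcal L_0$ be the subspace given by Lemma~\ref{lem:diag}.
Every $\x\in\mathcal L_0\cap[-1,1]^m$ has $\x^\top\bG\x\le400\tau^2/m$.
For such $\x$, the set $T(\x)=\{(a,b):|\h_a^\top\bD(\x)\h_b|=\theta\}$ therefore satisfies
\begin{equation}\label{eq:T}
|T(\x)|\le\frac{400\tau^2}{m\theta^2}=\frac{400}{4096}\,m<\frac m{10}.
\end{equation}

\paragraph{Step 2: the walk.}
Start at $\x=0$. The walk stays in the polytope
\[
\mathcal K=\big\{\x\in\mathcal L\cap\mathcal L_0\cap[-1,1]^m:\ |\h_a^\top\bD(\x)\h_b|\le\theta\text{ for all }a,b\big\}.
\]
Let $F(\x)=\{i:|x_i|=1\}$.
While $|F(\x)|<m/2$, choose a unit vector $\y\in\mathcal L\cap\mathcal L_0\cap\mathcal V(\x)$ such that
\[
\y\perp\x,\qquad y_i=0\ \ \text{for }i\in F(\x),\qquad \h_a^\top\bD(\y)\h_b=0\ \ \text{for }(a,b)\in T(\x).
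\]
Here $\mathcal V(\x)$ is the subspace from Lemma~\ref{lem:barrier}.
By \eqref{eq:T}, these conditions have total codimension less than $4\cdot m/10+m/2+2\le m$, so $\y$ exists.
Move to $\x+t\y$, where $t$ is the largest number in $[0,1/(2\sqrt m)]$ that keeps the point in $\mathcal K$.
The direction $\y$ preserves all tight inequalities, so $t>0$ and the sets $F$ and $T$ never shrink.

\paragraph{Step 3: termination and the spectral bound.}
Each step increases $\|\x\|^2$ by exactly $t^2$, so the squared step lengths sum to at most $m$.
Thus at most $4m^2$ steps have the full length $1/(2\sqrt m)$.
Every shorter step enlarges $F$ or $T$, which can happen at most $2m$ times.
The walk therefore stops after $O(m^2)$ steps, at a point of $\mathcal K$ with $|F|\ge m/2$.
Summing Lemma~\ref{lem:barrier} over the steps gives
\[
\|\bD(\x)\|\le\Phi(\x)\le(2+800)\sqrt{2d/m}\le1200\sqrt{d/m}.
\]
All the bounds are invariant under $\x\mapsto-\x$.
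One of the two vectors $\pm\x$ has at least $m/4$ coordinates equal to $-1$. \qed

\subsection{Detailed proof of Theorem~\ref{thm:main}}

Put $k_0=5\cdot10^8\,n/\epsilon$.
Start from $\s=\one$, and repeat the following round while the support $S$ of $\s$ has size $k>k_0$.

\paragraph{One round.}
Suppose $\A_\s$ is positive definite.
Put $\B_i=s_i\A_\s^{-1/2}\A_i\A_\s^{-1/2}$ for $i\in S$; these matrices sum to $\I_d$.
Apply Lemma~\ref{lem:gen} to the $2n$ points $\A_\s^{1/2}\z_u$ and $\A_\s^{-1/2}\z_u$.
This gives generators with total squared length at most $\tau=1200n$.
Let $\mathcal L$ be the space of $\x\in\RR^S$ with $\sum_{i\in S}s_ix_i\C\ee_i=0$. Its codimension is at most $n\le k/10$.

Take $\x$ from Lemma~\ref{lem:walk}, and set $s_i'=s_i(1+x_i)$ on $S$ and $s'_i=0$ elsewhere.
Then $\s'\ge0$, $\C\s'=\C\s$, and the support of $\s'$ has size at most $3k/4$. Moreover,
\[
\A_{\s'}=\A_\s^{1/2}(\I+\bD)\A_\s^{1/2},
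\qquad
\|\bD\|\le\rho_k:=1200\sqrt{n/k}\le\tfrac12 .
\]
In particular, $\A_{\s'}$ is positive definite.

Let $\bxi$ be a difference of two of the $2n$ points.
Write $\bxi=\|\bxi\|\sum_ac_a\h_a$ with $\sum_a|c_a|\le1$. Then
\[
|\bxi^\top\bD\bxi|\le\|\bxi\|^2\max_{a,b}|\h_a^\top\bD\h_b|\le76800\,\frac nk\,\|\bxi\|^2 .
\]
The bias term in \eqref{eq:split} lies between $0$ and $2\rho_k^2\I$. Therefore
\[
\big|\bxi^\top(\I+\bD)^{-1}\bxi-\|\bxi\|^2\big|\le\Big(76800\,\frac nk+2\rho_k^2\Big)\|\bxi\|^2\le\eta_k\|\bxi\|^2,
\qquad \eta_k:=3\cdot10^6\,\frac nk .
\]
For $\z=\z_u-\z_v$, take $\bxi=\A_\s^{1/2}\z$ in the first bound and $\bxi=\A_\s^{-1/2}\z$ in the second.
The round thus changes each of $\z^\top\A_\s\z$ and $\z^\top\A_\s^{-1}\z$ by a factor $1\pm\eta_k$.
It also gives $(1-\rho_k)\A_\s\preceq\A_{\s'}\preceq(1+\rho_k)\A_\s$.

\paragraph{Summing over the rounds.}
The support sizes at the starts of the rounds exceed $k_0$ and shrink by a factor of at most $3/4$ each time.
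So there are $O(\log m)$ rounds, and
\[
\sum\eta_k\le4\eta_{k_0}=0.024\,\epsilon\le\frac\epsilon2,
\qquad
\sum\rho_k\le\frac{\rho_{k_0}}{1-\sqrt{3/4}}\le0.41\sqrt\epsilon\le\frac{\sqrt\epsilon}2 .
\]
If nonnegative numbers $\gamma_j$ sum to at most $\gamma/2$ with $\gamma\le1$, then $\prod_j(1+\gamma_j)\le e^{\gamma/2}\le1+\gamma$ and $\prod_j(1-\gamma_j)\ge1-\gamma$.
This proves \eqref{eq:spec}--\eqref{eq:inv}. The final size is at most $k_0$. \qed

\section{Proof of Theorem~\ref{thm:lower}}\label{app:lower}

Let $H$ be an $\epsilon$-resistance sparsifier with $m$ edges.
Let $a_u$ be the weighted degree of $u$ in $H$, and let $k_u\ge1$ be its number of neighbors in $H$.
Since $\epsilon\le1/2$, Lemma~\ref{lem:J} gives $J\le3\epsilon n$.

The columns of the symmetric matrix $\E=\LL_H-\LL_G$ are orthogonal to $\one$.
Lemma~\ref{lem:test} for $G$ gives $\E\LL_G^\dagger\E\succeq\E^2/(2D)$.
Applying the same lemma for $H$ to each column of $\E$, we obtain
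\begin{equation}\label{eq:rows}
J\ge\frac1{2D}\tr(\LL_H^\dagger\E^2)\ge\frac14\sum_u\frac1{a_uD}\sum_vE_{uv}^2 .
\end{equation}

We claim that, for every $u$,
\begin{equation}\label{eq:row}
\frac1{a_uD}\sum_vE_{uv}^2\ge f(k_u),
\qquad\text{where}\quad f(k)=\frac{\max\{1-k/D,\,0\}^2}{k+1}.
\end{equation}
Write $a=a_u$ and $k=k_u$. We may assume $k<D$.
We have $-E_{uu}=D-a$.
Since $G$ is simple and unweighted, the sum of $-E_{uv}$ over the $k$ neighbors $v$ of $u$ in $H$ is at least $a-k$.
\begin{itemize}
\item Suppose $a\le D$. These $k+1$ numbers sum to at least $D-k$, so $\sum_vE_{uv}^2\ge(D-k)^2/(k+1)$. Dividing by $aD\le D^2$ gives \eqref{eq:row}.
\item Suppose $a>D$. The $k$ off-diagonal numbers give $\sum_vE_{uv}^2\ge(a-k)^2/k$. Dividing by $aD$ gives $(a/D)(1-k/a)^2/k\ge f(k)$.
\end{itemize}

The function $f$ is a product of two nonnegative, nonincreasing, convex functions on $[0,\infty)$, so it is convex.
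With $\bar k=2m/n\ge1$, Jensen's inequality and \eqref{eq:rows} give $3\epsilon\ge f(\bar k)/4$.
If $\bar k>D/2$, then $m>nD/4$.
Otherwise $f(\bar k)\ge1/(4(\bar k+1))\ge1/(8\bar k)$.
Then $\bar k\ge1/(96\epsilon)$, that is, $m\ge n/(192\epsilon)$. \qed

\section{Proof of Theorem~\ref{thm:upper}}\label{app:upper}

Work in the space $\one^\perp$, of dimension $d=n-1$.
For an edge $e=uv$, put $\A_e=w_e(\ee_u-\ee_v)(\ee_u-\ee_v)^\top$. These matrices sum to $\LL_G$, which is invertible on $\one^\perp$.
Put $\z_u=\ee_u-\one/n$.
Let $C_{ue}=w_e$ if $u$ is an endpoint of $e$, and $C_{ue}=0$ otherwise.

Apply Theorem~\ref{thm:main}, and give each edge $e$ the weight $s_ew_e$ in $H$.
Then \eqref{eq:spec} is the spectral guarantee, and it implies that $H$ is connected.
Equation \eqref{eq:inv} is the resistance guarantee, and $\C\s=\C\one$ says that the weighted degrees agree. \qed

\section{Proof of Theorem~\ref{thm:complete}}\label{app:complete}

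By scaling, give every edge of $G=K_n$ the weight $1/n$.
Then $\LL_G=\I-\one\one^\top/n$ and $R^G_{uv}=2$ for all $u\ne v$.

\paragraph{Lower bound.}
Let $\epsilon\le1/10$, and let $H$ be an $\epsilon$-resistance sparsifier with $m$ edges.
Write $\W$ for its weighted adjacency matrix, $a_u$ for its weighted degrees, and $R$ for its resistances.

We first bound the degrees.
Fix $u'\ne u$ and put $\bphi=\LL_H^\dagger(\ee_u-\ee_{u'})$.
For every $v\ne u$, polarization gives
\[
\phi_u-\phi_v=\tfrac12(R_{uv}+R_{uu'}-R_{vu'})\ge1-3\epsilon .
\]
Since $\sum_vW_{uv}(\phi_u-\phi_v)=1$, we get $a_u\le\alpha:=1/(1-3\epsilon)$.
Foster's identity gives $\sum_ua_u\ge(n-1)/(1+\epsilon)$.
As $\W$ has $2m$ nonzero entries, Cauchy--Schwarz yields
\[
\|\W\|_F^2\ge\frac{(n-1)^2}{2m(1+\epsilon)^2}.
\]

Here $J=\tr(\LL_H^\dagger\E^2)$, with $\E=\diag(a_u)-\W-\I+\one\one^\top/n$.
Apply Lemma~\ref{lem:test} with $\bxi=\E\ee_v$ and $\y=-\W\ee_v/\alpha$, and sum over $v$:
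\[
J\ge-\frac2\alpha\tr(\E\W)-\frac1{\alpha^2}\tr(\W\LL_H\W).
\]
The matrix $\W$ has zero diagonal and nonnegative entries. Hence
\[
\tr(\E\W)=-\|\W\|_F^2+\frac1n\sum_ua_u\le-\|\W\|_F^2+\alpha,
\qquad
\tr(\W\LL_H\W)=\sum_ua_u(\W^2)_{uu}-\tr\W^3\le\alpha\|\W\|_F^2 .
\]
It follows that $J\ge\|\W\|_F^2/\alpha-2$.
Lemma~\ref{lem:J} gives $J\le2\epsilon n/(1-\epsilon)$, so
\[
\frac{(1-3\epsilon)(n-1)^2}{2m(1+\epsilon)^2}\le\frac{2\epsilon n}{1-\epsilon}+2 .
\]
Letting $n\to\infty$ gives $\liminf m^*/n\ge(1-3\epsilon)(1-\epsilon)/\big(4\epsilon(1+\epsilon)^2\big)$.

\paragraph{Upper bound.}
Fix an even $k\ge36$.
We use two facts about a uniformly random simple $k$-regular graph as $n\to\infty$.
With probability tending to one, all its adjacency eigenvalues on $\one^\perp$ have absolute value at most $3\sqrt k$~\cite{Fri}.
With probability tending to a positive limit, it has no $4$-cycle~\cite{Bol}.
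So a graph $H$ with both properties exists for all large $n$.

Let $\PP$ be its adjacency matrix divided by $k$.
On $\one^\perp$ we have $\|\PP\|\le3/\sqrt k\le1/2$. There, $(\I-\PP)^{-1}$ differs from $\I+\PP+\PP^2$ by at most $54k^{-3/2}$ in norm.
Also $(\PP^2)_{uu}=1/k$, and $0\le(\PP^2)_{uv}\le1/k^2$ for $u\ne v$ because there is no $4$-cycle.
Give each edge the weight $c/k$, so that $\LL_H=c(\I-\PP)$. For $\bb=\ee_u-\ee_v$ we get
\[
R^H_{uv}=\frac1c\Big(2+\bb^\top\PP\bb+\bb^\top\PP^2\bb+O(k^{-3/2})\Big)
=\frac2c\Big(1+\frac{\mathbf 1[uv\notin H]}k+O(k^{-3/2})\Big),
\]
with absolute implied constants.
For $c=1+1/(2k)$, every relative error is at most $1/(2k)+O(k^{-3/2})$.
This is at most $\epsilon$ for some even $k=(1+O(\sqrt\epsilon))/(2\epsilon)$, and $H$ has $nk/2$ edges. \qed

\section{Proof of Theorem~\ref{thm:lp}}\label{app:lp}

\paragraph{Upper bound.}
By Schoenberg's theorem~\cite{Schoen}, for $0<p\le2$ the function $|a-b|^p$ on any finite subset of $\RR$ is a squared Euclidean distance.
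So for each coordinate $i$ there is a Gram matrix $\A_i\in\RR^{n\times n}$ with
\[
(\ee_u-\ee_v)^\top\A_i(\ee_u-\ee_v)=|y_u(i)-y_v(i)|^p\qquad\text{for all }u,v.
\]
We may assume that the points are not all equal, so that $\A=\sum_i\A_i\ne0$.
Every $\A_i$ vanishes on the kernel of $\A$.
Restrict to the range of $\A$, which has dimension $d\le n$, and let $\z_u$ be the orthogonal projection of $\ee_u$ onto it.
Then \eqref{eq:fwd}, with $\C=0$, is exactly \eqref{eq:lp}.

A finite subset of $L_1$ is isometric to a subset of a finite-dimensional $\ell_1$ space~\cite{Ball}.
Apply \eqref{eq:lp} with $p=1$ and accuracy $\epsilon/3$.
The map $\y\mapsto(s_iy(i))_{i:s_i>0}$ then has distortion at most $(1+\epsilon/3)/(1-\epsilon/3)\le1+\epsilon$.

\paragraph{Lower bound.}
Put $r=n-1$ and index the coordinates by the edges of $K_r$.
Take the origin and the $r$ points $\y_u$, where $\y_u$ is the indicator vector of the edges at $u$.
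Then $\|\y_u\|_p^p=r-1$ and $\|\y_u-\y_v\|_p^p=2(r-2)$.

Suppose $\s$ satisfies \eqref{eq:lp}, and put $a_u=\sum_{v\ne u}s_{uv}$. Then
\[
a_u=(1\pm\epsilon)(r-1),\qquad a_u+a_v-2s_{uv}=(1\pm\epsilon)\,2(r-2).
\]
Hence every $s_{uv}$ is at most $1+2\epsilon r$, while the sum of all of them is at least $(1-\epsilon)\binom r2$.
The number of nonzero entries is therefore at least $(1-\epsilon)\binom r2/(1+2\epsilon r)=\Omega(\min\{n^2,n/\epsilon\})$. \qed

\end{document}
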